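\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Hypothesis}{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\av}{\mathsf p}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}

\title{Large deviations for the dynamic $\Phi^4_4$ model\\ at the critical scaling}
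\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stochastic Allen--Cahn equation on a lattice of mesh $\delta$ in the four-dimensional torus, when $\delta$ and the intensity $\e$ of the noise vanish together. We assume that $\e\log\delta^{-1}$ converges to an arbitrary finite number $\rho\geq0$, and we renormalize the mass by fixing the position of the two wells. We prove a large deviation principle for the trajectories and for the invariant measure. In contrast with dimensions two and three, the renormalization is visible in the action functional, where the cubic term is multiplied by $(1+9\rho/8\pi^2)^{-1}$. The usual Freidlin--Wentzell action is therefore correct for $\rho=0$ and for no positive value of $\rho$.
\end{abstract}

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{eq}
\partial_t u=\Delta u-u^3-\mu\,u+\sqrt{2\e}\,\xi^\delta
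\end{equation}
on the $d$-dimensional torus. The noise $\xi^\delta$ is white in time and has correlation length $\delta$ in space. The mass $\mu$ may depend on $\e$ and $\delta$. We are interested in the large deviations of the solution when both $\e$ and $\delta$ tend to zero.

If one lets $\e\to0$ first and $\delta\to0$ afterwards, with $\mu=m$ fixed, the natural action functional is
\begin{equation}\label{naive}
\frac14\int_0^T|\partial_tu-\Delta u+u^3+m\,u|^2_{L^2}\,dt .
\end{equation}
This iterated limit was studied by Cerrai and Freidlin \cite{CF} for Lipschitz nonlinearities. For $d=2,3$, Hairer and Weber \cite{HW} proved that \eqref{naive} governs every joint limit, provided $\mu$ contains the usual counterterms. These counterterms leave no trace in the action. Their proof uses regularity structures, and they left the case $d\geq4$ open. Cerrai and Debussche \cite{CD} then treated every dimension, and polynomials of every odd degree, without renormalization. On the torus, for $d\geq 3$, they require $\e\,\delta^{2-d}\to0$, so that the stochastic convolution vanishes in $L^p$. For the invariant measures with $d=2,3$, see \cite{BG,KM}.

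The dimension $d=4$ is critical. All scales between $\delta$ and $1$ contribute equally, and the relevant parameter is $\e\log\delta^{-1}$ rather than $\e\,\delta^{-2}$. In the present paper we take $d=4$, we regularize \eqref{eq} by a lattice of mesh $\delta$, and we assume
\begin{equation}\label{scaling}
\e\log\delta^{-1}\longrightarrow\rho\in[0,\infty).
\end{equation}
Thus $\delta$ may be exponentially small in $1/\e$, and $\rho$ need not be small. We fix $\mu$ by asking that the spatial average of the field be close to $\pm b$ at equilibrium. We prove a large deviation principle in $C([0,T];H^{-\sigma})$, for every $\sigma>1$, with action functional
\begin{equation}\label{action}
I_T(u)=\frac14\int_0^T\big|\partial_tu-\Delta u+\la_\rho\,u\,(u^2-b^2)\big|^2_{L^2}\,dt,\qquad
\la_\rho=\Big(1+\frac{9\rho}{8\pi^2}\Big)^{-1}.
\end{equation}
We also prove the corresponding principle for the invariant measure, and we show that no choice of $\mu$ gives a double well with a different coefficient (Theorem \ref{main} and Corollary \ref{sharp}). So the conclusion of \cite{HW} persists in dimension four when $\e\log\delta^{-1}\to0$, and it fails when $\rho>0$. In the latter case even the law of large numbers is an Allen--Cahn equation with a modified cubic term.

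The number $\la_\rho$ is the one-loop running coupling constant. Its flow is classical. It has been controlled rigorously in the study of the equilibrium correlations of the weakly coupled $\ph^4_4$ model \cite{GK,FMRS,BBS}, whose scaling limits are Gaussian (see also \cite{ADC}). Those works concern typical fluctuations at equilibrium. Here we need fields that are larger by a factor $\e^{-1/2}$, and we need their dynamics. For critical stochastic PDEs that require counterterms of all orders, the closest results we know are those of Gabriel and Rosati \cite{GR} and of Deng and Shen \cite{DS}. They concern the linear Anderson model, term by term in \cite{GR} and for small effective coupling in \cite{DS}.

Our proof has two parts. First, we integrate out the scales of the invariant measure with Polchinski's equation \cite{Pol}. In the spirit of Ba{\l}aban's background field method \cite{Bal}, the effective potential is written as the value of a classical variational problem plus a remainder. The classical problem is convex. This allows us to keep the remainder small uniformly over all fields, after a truncation that can only lower the potential. No cluster expansion is needed.

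Second, we represent the invariant measure by the diffusion associated with Polchinski's equation, as in \cite{BBD}, and we differentiate this diffusion with respect to its starting point, as in \cite{She}. The derivative is a vector field close to a translation. Integration by parts along it gives a replacement estimate of the type introduced by Kipnis, Olla and Varadhan \cite{KOV}, and this identifies the drift of the macroscopic equation.

The argument uses reversibility, and this is why we use a lattice instead of the colored noise of \cite{CD,HW}. We do not treat the case $\rho=\infty$.

\section{Notations}

Let $\T^4=\R^4/\mathbb Z^4$. For an even integer $N$ we set $\delta=1/N$ and $\Lambda=\delta\mathbb Z^4/\mathbb Z^4$. For $\ph\in\R^\Lambda$ we write $\int\ph=\delta^4\sum_x\ph(x)$, and $\bar\ph$ for the average of $\ph$. The corresponding norms and scalar product are $|\cdot|_p$ and $\lb\cdot,\cdot\rb$. On $\Lambda$, the symbols $\nabla$ and $\Delta$ stand for the nearest-neighbor gradient and Laplacian, and $\omega(p)\asymp|p|^2$ is the symbol of $-\Delta$.

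We identify $\ph$ with the trigonometric polynomial on $\T^4$ that has the same Fourier coefficients for $|p|_\infty<\pi N$, and no others. The Sobolev spaces $H^\sigma$ are those of $\T^4$. Derivatives with respect to the field are denoted by $D$, and the derivative of a real function is identified with its $L^2$ gradient.

For a smooth map $G:\R^\Lambda\to\R^\Lambda$ and a length $r>0$, we set
\[
[G]_{j,r}=\sum_{y_1,\dots,y_j\in\Lambda}\Big(1+\max_i\frac{|y_i|}r\Big)^3\sup_{x,\ph}\big|\partial_{x+y_1}\cdots\partial_{x+y_j}G(\ph)(x)\big|,
\qquad \|G\|_r=\sum_{j=0}^5r^{3-j}[G]_{j,r}.
\]
Here $\partial_y=\partial/\partial\ph(y)$, and $[G]_{0,r}=\sup|G(\ph)(x)|$. For matrix-valued maps, the second index of the matrix is treated as one more variable $y$. Since the weight is submultiplicative, these seminorms obey the product rule and the chain rule
\begin{equation}\label{chain}
[G\circ Z]_{j,r}\leq c_j\sum_{i=1}^j[G]_{i,r}\max_{1\leq l\leq j}[Z]^i_{l,r},\qquad j\geq 1.
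\end{equation}
On the right-hand side, the supremum in $[G]_{i,r}$ may be restricted to the range of $Z$.

Moreover, $|D^jG(\ph)(\psi_1,\dots,\psi_j)(x)|$ is at most $[G]_{j,r}$ times the average of $\prod_i|\psi_i(x+y_i)|$ under a law for $(y_1,\dots,y_j)$ that does not depend on $x$ or $\ph$. We write $\av$ for convolution with a deterministic probability measure, which may change from line to line. For example, $|DG(\ph)\psi|\leq[G]_{1,r}\,\av|\psi|$.

The map $\ph\mapsto r\ph(r\,\cdot)$ carries $\Lambda$ to a lattice of mesh $a=\delta/r$ and side $L=1/r$. It preserves $|\nabla\ph|_2$ and $|\ph|_4$, and it turns $\|\cdot\|_r$ into $\|\cdot\|_1$ for gradients of potentials. We call this \emph{working in units of $r$}.

For $f\in C_c^\infty([0,\infty))$, $t\leq1$ and $r=\max(\sqrt t,\delta)$, summation by parts gives
\begin{equation}\label{kernel}
|f(-t\Delta)(x,y)|\leq c_{f,l}\,(\delta/r)^4\,(1+|x-y|/r)^{-l},\qquad l\geq0,
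\end{equation}
and each discrete gradient costs a further factor $c/r$.

Constants never depend on $\e$, $N$ or the scale. Two parameters $A$ and $M$ appear in Section \ref{rg}. A constant $c$ depends on neither of them, $c_A$ may depend on $A$, and $c_M$ may depend on both. Limits are taken along sequences $\e\to0$, with $A$ and $M$ fixed.

\section{The model}

The lattice version of \eqref{eq} is
\begin{equation}\label{model}
du(t)=-D\cH(u(t))\,dt+\sqrt{2\e}\,dw^\delta(t),\qquad
\cH(u)=\frac12|\nabla u|_2^2+\int\Big(\frac{u^4}4+\frac\mu2u^2\Big),
\end{equation}
where $w^\delta$ is a standard Wiener process in $L^2(\Lambda)$. This equation is globally well posed and reversible with respect to the probability measure $\pi_\e\propto e^{-\cH/\e}\,du$. We write $\PP_\varpi$ for the law of the solution with initial distribution $\varpi$.

\begin{Hypothesis}\label{H1}
We have $N=N(\e)\to\infty$ and $\e\log N\to\rho\in[0,\infty)$.
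\end{Hypothesis}

\begin{Hypothesis}\label{H2}
The mass $\mu=\mu(\e)$ is such that $\int\bar u^2\,d\pi_\e\to b^2$, for some $b>0$.
\end{Hypothesis}

We use three classical correlation inequalities.

By Griffiths' inequalities \cite[Chapter 4]{GJ}, the continuous function $\mu\mapsto\int\bar u^2d\pi_\e$ decreases from $+\infty$ to $0$. Hence Hypothesis \ref{H2} can be satisfied for every $b>0$.

By Lebowitz' inequality \cite[Chapter 4]{GJ}, we have $\int\bar u^4d\pi_\e\leq3(\int\bar u^2d\pi_\e)^2$. Together with the Paley--Zygmund inequality, this shows that
\begin{equation}\label{UI}
\text{if $\bar u^2$ converges in $\pi_\e$-probability to a constant, then so does its mean.}
\end{equation}

Finally, Gaussian domination \cite{FSS} states that
\begin{equation}\label{GD}
\int e^{\lb u,J\rb/\e}\,d\pi_\e\leq\exp\Big(\frac1{2\e}\lb J,(-\Delta)^{-1}J\rb\Big)\qquad\text{whenever }\bar J=0.
\end{equation}

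\section{The skeleton equation}

Let $\la_\rho$ be as in \eqref{action}. For $x\in H^1$ we set
\[
U(x)=\int_{\T^4}\Big(\frac12|\nabla x|^2+\frac{\la_\rho}4(x^2-b^2)^2\Big),
\]
and we set $U=+\infty$ outside $H^1$. Given a control $v\in L^2(0,T;L^2)$, we consider
\begin{equation}\label{skel}
\partial_tu=\Delta u-\la_\rho\,u\,(u^2-b^2)+v=-DU(u)+v.
\end{equation}
By a solution we mean a function in $L^\infty(0,T;H^1)\cap C([0,T];H^{-\sigma})$ that satisfies \eqref{skel} in the sense of distributions. We define $I_T(u)=\frac14\int_0^T|v|_2^2\,dt$ if $u$ solves \eqref{skel} for some control $v$, and $I_T(u)=+\infty$ otherwise.

\begin{Lemma}\label{uniq}
A solution of \eqref{skel} is determined by $u(0)$ and $v$.
\end{Lemma}

\begin{proof}
Since $H^1\subset L^4$, the difference $y$ of two solutions lies in $L^2(0,T;H^1)$ and $\partial_ty$ lies in $L^2(0,T;H^{-1})$. The energy identity and the monotonicity of the cube give $\frac d{dt}|y|_2^2\leq2\la_\rho b^2|y|_2^2$. Gronwall's lemma concludes the proof.
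\end{proof}

\section{The large deviation result}

Fix $\sigma>1$ and $T>0$. We say that the initial laws $\varpi_\e$ are \emph{well prepared} for $x\in H^1$ if $\varpi_\e\leq e^{K/\e}\pi_\e$ for some $K$, and if $\varpi_\e$ is supported in a ball of $H^{-\sigma}$ centered at $x$ whose radius tends to zero.

\begin{Theorem}\label{main}
Assume Hypotheses \ref{H1} and \ref{H2}. Then the following large deviation principles hold, with speed $1/\e$ and with good action functionals.
\begin{enumerate}
\item[(i)] The measures $\pi_\e$ satisfy a large deviation principle in $H^{-\sigma}$, with action $U$.
\item[(ii)] If $\varpi_\e$ is well prepared for $x$, the laws $\PP_{\varpi_\e}$ satisfy a large deviation principle in $C([0,T];H^{-\sigma})$. The action is $I_T(u)$ if $u(0)=x$, and $+\infty$ otherwise.
\item[(iii)] The stationary laws $\PP_{\pi_\e}$ satisfy a large deviation principle in the same space, with action $U(u(0))+I_T(u)$.
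\end{enumerate}
\end{Theorem}

By (i), well prepared laws exist for every $x\in H^1$. It suffices to condition $\pi_\e$ on balls around $x$ that shrink slowly enough.

\begin{Corollary}\label{sharp}
Assume Hypothesis \ref{H1}. Suppose that, for some choice of $\mu(\e)$, the measures $\pi_\e$ satisfy a large deviation principle in $H^{-\sigma}$ with action $\int(\frac12|\nabla x|^2+\frac\la4(x^2-b^2)^2)$, where $\la,b>0$. Then $\la=\la_\rho$. In particular, $\la=1$ is possible if and only if $\rho=0$.
\end{Corollary}

\begin{proof}
We have $\bar u^2\to b^2$ in probability, so Hypothesis \ref{H2} holds by \eqref{UI}. The claim follows from Theorem \ref{main} and the uniqueness of the action functional.
\end{proof}

We deduce Theorem \ref{main} from two conditions on the invariant measure, which are verified in Section \ref{verif}. A family of probability measures $\varpi_\e$ is called \emph{$K_0$-regular} if $\|d\varpi_\e/d\pi_\e\|_{L^2(\pi_\e)}\leq e^{K_0/\e}$. For laws on path space we use the same term, with $\PP_{\pi_\e}$ in place of $\pi_\e$.

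\medskip
\noindent\emph{Condition 1.} Statement (i) holds for every $\sigma>1$.

\medskip
\noindent\emph{Condition 2.} For every $K_0$ there is $E_1$ with the following property. For each trigonometric polynomial $J$ there are bounded functions $\Psi_\e$ and $\Upsilon_\e\geq0$ on $\R^\Lambda$ such that, for all $\alpha\in\R$ and $f\in C_c^\infty(\R^\Lambda)$,
\begin{equation}\label{repl}
\int\Big(\alpha\big[\lb D\cH,J\rb-\Psi_\e\big]-\alpha^2\,\Upsilon_\e\Big)f^2\,d\pi_\e\leq\e^2\int|Df|_2^2\,d\pi_\e .
\end{equation}
Uniformly over $K_0$-regular families, $\int\Upsilon_\e\,d\varpi_\e$ tends to zero and $\int\Psi_\e\,d\varpi_\e$ is bounded. If in addition $\varpi_\e$ converges to the Dirac mass at $x\in H^{-\sigma}$, then $|x|_{H^1}\leq E_1$ and $\int\Psi_\e\,d\varpi_\e\to\lb DU(x),J\rb$.

\subsection{Proof of Theorem \ref{main}}

\begin{Lemma}\label{tight}
Every $K_0$-regular family of laws is exponentially tight in $C([0,T];H^{-\sigma})$.
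\end{Lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, it is enough to consider $\PP_{\pi_\e}$. Let $J$ be a normalized real Fourier mode of frequency $p$. As in \cite{LZ}, we write \eqref{model} forward and backward in time and subtract. This expresses $\lb u(t)-u(t'),J\rb$ as half the difference of two centered Gaussian variables of variance $2\e|t-t'|$. Combined with \eqref{GD}, this shows that the increment is sub-Gaussian with variance parameter $c\,\e\min(|t-t'|,|p|^{-2})$.

Take $1<\sigma'<\sigma$ and $0<\kappa<\min(1,\sigma'-1)$. Summing over $p$ with Jensen's inequality, we get
\[
\mathbb E\exp\Big(\frac{|u(t)-u(t')|^2_{H^{-\sigma'}}}{c\,\e\,|t-t'|^\kappa}\Big)\leq2 .
\]
The Garsia--Rodemich--Rumsey inequality now controls a H\"older seminorm of $u$ in $H^{-\sigma'}$, and Condition 1 controls $|u(0)|_{H^{-\sigma'}}$. The Arzel\`a--Ascoli theorem completes the proof.
\end{proof}

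Let $\QQ$ have finite relative entropy with respect to $\PP_\varpi$. By \cite{Leo}, under $\QQ$ the process solves \eqref{model} with an additional adapted drift $v$, and
\begin{equation}\label{ent}
\frac14\,\mathbb E_\QQ\int_0^T|v|_2^2\,dt\leq\e\,\mathrm{Ent}(\QQ\,|\,\PP_\varpi).
\end{equation}
The same holds if the reference process already carries a deterministic drift.

\begin{Lemma}\label{limit}
Let $\QQ_\e$ be $K_0$-regular and supported in balls of vanishing radius around a path $u$. Let $v_\e$ be the corresponding drifts, and assume that $\mathbb E_{\QQ_\e}v_\e\to v$ weakly in $L^2(0,T;L^2)$. Then $u$ solves \eqref{skel} with control $v$.
\end{Lemma}

\begin{proof}
Denote the canonical process by $u_\e$. Its one-time marginals under $\QQ_\e$ are $K_0$-regular and converge to the Dirac mass at $u(t)$. Hence $|u(t)|_{H^1}\leq E_1$ for all $t$.

Fix $J$ and set $Y_\e=\lb D\cH,J\rb-\Psi_\e$. The Dirichlet form of \eqref{model} is $\e\int|Df|_2^2\,d\pi_\e$. Thus \eqref{repl} and the Feynman--Kac formula, applied first to the potential truncated from above, give
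\[
\mathbb E_{\PP_{\pi_\e}}\exp\Big(\frac1\e\int_0^t(\alpha Y_\e-\alpha^2\Upsilon_\e)(u_\e(s))\,ds\Big)\leq1 .
\]
We have $\mathrm{Ent}(\QQ_\e|\PP_{\pi_\e})\leq2K_0/\e$. The entropy inequality, used with $\pm\alpha$, therefore yields
\[
\Big|\mathbb E_{\QQ_\e}\int_0^tY_\e(u_\e(s))\,ds\Big|\leq\frac{2K_0}\alpha+\alpha\,\mathbb E_{\QQ_\e}\int_0^t\Upsilon_\e(u_\e(s))\,ds,\qquad\alpha>0.
\]
Letting $\e\to0$ and then $\alpha\to\infty$, we see that the left-hand side tends to zero.

Now test the equation for $u_\e$ against $J$ and take expectations. By Condition 2 and dominated convergence,
\[
\lb u(t)-u(0),J\rb=\int_0^t\lb v(s)-DU(u(s)),J\rb\,ds .\qedhere
\]
\end{proof}

We can now prove (ii). By Lemma \ref{tight} and \cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ}, it suffices to prove the upper and lower bounds for small balls $B(u,\varrho)$. We may assume $u(0)=x$.

\emph{Upper bound.} Suppose that $\lim_{\varrho\to0}\limsup_{\e\to 0}\e\log\PP_{\varpi_\e}(B(u,\varrho))=-k$ is finite. Choose a subsequence and radii $\varrho_\e\to0$ along which $\e\log\PP_{\varpi_\e}(B(u,\varrho_\e))\to-k$. Let $\QQ_\e$ be $\PP_{\varpi_\e}$ conditioned on this ball.

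This family is regular. By \eqref{ent}, the mean drifts have a weak limit point $v$ with $\frac14\int_0^T|v|_2^2\,dt\leq k$. Lemma \ref{limit} gives $I_T(u)\leq k$.

\emph{Lower bound.} Let $u$ solve \eqref{skel} with control $v$. Let $\QQ_\e$ be the law of \eqref{model} started from $\varpi_\e$, with additional drift equal to the Fourier truncation of $v$. By Girsanov's formula, this family is regular and $\e\,\mathrm{Ent}(\QQ_\e|\PP_{\varpi_\e})\to I_T(u)$. It is tight by Lemma \ref{tight}.

Let $u'$ belong to the support of one of its limit points. Along a subsequence there are radii $\varrho_\e\to0$ with $\e\log\QQ_\e(B(u',\varrho_\e))\to0$. By \eqref{ent}, conditioning $\QQ_\e$ on these balls changes the drift by a term that vanishes in $L^2$. So Lemma \ref{limit} shows that $u'$ solves \eqref{skel} with control $v$. Since $u'(0)=x$, Lemma \ref{uniq} gives $u'=u$.

Therefore $\QQ_\e(B(u,\varrho))\to1$ for each $\varrho>0$. The entropy inequality then gives
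\[
\liminf_{\e\to0}\e\log\PP_{\varpi_\e}(B(u,\varrho))\geq-I_T(u).
\]

To prove (iii), factor $\PP_{\pi_\e}(B(u,\varrho_\e))$, with $\varrho_\e\to0$, into $\pi_\e(B(u(0),\varrho_\e))$ and the probability under the conditioned initial law. That law is well prepared along any subsequence on which the first factor is not superexponentially small. So (i) and (ii) give the upper bound. Conditioning on slowly shrinking balls around $u(0)$ gives the lower bound. \qed

\section{The effective potentials}\label{rg}

From now on, $t$ and $s$ denote squares of length scales, not times.

\subsection{The classical potentials}

Fix smooth nonincreasing functions $\theta,\zeta:[0,\infty)\to[0,1]$. We require $\theta(0)=1$, $\theta'(0)=-1$ and $\theta=0$ on $[1,\infty)$. We also require $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. Set
\[
\dot C_t=-\theta'(-t\Delta),\qquad C_t=\int_0^t\dot C_s\,ds,\qquad S_r=\zeta(-r^2\Delta),\qquad E_r=\operatorname{Range}\theta(-r^2\Delta).
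\]
The symbol of $C_t$ is $(1-\theta(t\omega))/\omega$. It is at most $ct$, and it equals $t$ at $p=0$. The operator $S_r$ is the identity on $E_r$, and $\dot C_s$ maps into $E_r$ when $s\geq r^2$.

Given $A\geq1$, let $W_r$ be the even convex function on $\R$ with
\[
W_r(0)=0,\qquad W_r''(u)=3u^2\,\zeta(r|u|/A).
\]
It equals $u^4/4$ for $r|u|\leq A$, it has bounded derivatives, and it decreases when $r$ increases. For $0<\la\leq3$ we define
\[
\cT^{\la,r}_t(\ph)=\min_u\Big\{\la\int W_r(u)+\frac12\lb u-\ph,C_t^{-1}(u-\ph)\rb\Big\},\qquad \Phi^{\la,r}_t=D\cT^{\la,r}_t,
\]
with $\cT_0^{\la,r}=\la\int W_r$. The function $\cT^{\la,r}_t$ is convex. Dropping the superscripts, the minimizer $u$ satisfies
\begin{equation}\label{EL}
u+C_t\Phi_t(\ph)=\ph,\qquad \Phi_t(\ph)=\la W_r'(u),\qquad\text{and}\qquad\partial_t\Phi_t=-D\Phi_t\,\dot C_t\Phi_t .
\end{equation}
The next lemma is proved in the Appendix.

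\begin{Lemma}\label{classical}
Work in units of any length between $\delta$ and $1$, and let $r=1/M$ with $M\geq1$.
\begin{enumerate}
\item[(i)] For $t\in[0,1]$ and $j\geq0$, we have $[\Phi_t]_{j,1}+[\partial_\la\Phi_t]_{j,1}\leq c_{M,j}$.
\item[(ii)] If $t=1$ and $\ph=S_1\psi$, then $|u|\leq c_0\,\av|\psi|$. Here $c_0\geq1$ and $\av$ do not depend on $A$, $M$, $\la$ or $\psi$.
\end{enumerate}
\end{Lemma}

We set $A_0=A/c_0$. By \eqref{EL}, the minimizer for $\cT_1^{\la,1/2}$ satisfies $|u-\ph|_\infty\leq c_1$, where $c_1$ depends only on $A$. Fix a smooth odd function $\chi$, constant near $\pm\infty$, such that $0\leq\chi'\leq1$ and $\chi(u)=u$ for $|u|\leq3A+c_1$. We put $\chi_r(u)=\chi(ru)/r$.

\subsection{One renormalization step}

A \emph{scale} is a pair $(r,t)$, where either $r=\delta$ and $t=0$, or $r>\delta$ and $t=r^2$. A potential is \emph{admissible} at this scale if it has the form
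\[
V=\cT_t^{\la,r}+P,\qquad\text{with}\qquad DV(\alpha\mathbf 1)=(m\alpha+\la\alpha^3+O(\alpha^5))\mathbf 1\quad\text{as }\alpha\to0 .
\]
Here $P$ is smooth, has bounded derivatives of all positive orders, and is invariant under the symmetries of $\Lambda$ and under $\ph\mapsto-\ph$. The condition on constant fields says that $DP(\alpha\mathbf 1)$ has no cubic term.

Let $\kappa$ be the symbol of $D^2V(0)=D^2P(0)$, so that $\kappa(0)=m$, and let $p_1$ be a lowest nonzero frequency. We associate with $V$ the scale-invariant numbers
\[
\eta=\|DP\|_r,\qquad \nu=r^2m,\qquad z=\frac{\kappa(p_1)-\kappa(0)}{\omega(p_1)},\qquad\tilde\la=\la\,(1+4tm).
\]

Let $r'=Mr$ and $t'=r'^2$. For $s\in[t,t']$, define $V_s$ by convolving $e^{-V/\e}$ with the centered Gaussian measure of covariance $\e(C_s-C_t)$ and writing the result as $e^{-V_s/\e}$. Let $\la'$ be the cubic coefficient of $DV_{t'}$ on constant fields. We set
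\begin{equation}\label{new}
\hat P=V_{t'}-\cT^{\la',r}_{t'},\qquad \Pi\ph=S_{r'}\chi_{r'}(\ph),\qquad V'=\cT^{\la',r'}_{t'}+\hat P\circ\Pi .
\end{equation}
Primes denote the numbers associated with $V'$.

\begin{Proposition}\label{step}
For every $A$ and every $M\geq M_0(A)$ there is $\eta_*>0$ with the following property. Suppose that $\la\in[\la_\rho/2,2]$, $\eta+\e\leq\eta_*$ and $r'\leq1/10$. Then $V'$ is admissible at scale $(r',t')$, and the following hold.
\begin{enumerate}
\item[(a)] For $s\in[t,t']$, we have $\|DV_s-\Phi_s^{\la,r}\|_{r'}+\|D\hat P\|_{r'}\leq c_M(\eta+\e)$.
\item[(b)] We have $V'\leq V_{t'}$ on $E_{r'}$. If $\ph\in E_{r'}$ and $r'|\ph|_\infty\leq A_0$, then
\[
V'(\ph)=V_{t'}(\ph),\qquad DV_{t'}(\ph)-DV'(\ph)=(1-S_{r'})D\hat P(\ph).
\]
\item[(c)] With the trace taken on the original lattice,
\begin{align*}
|\nu'-M^2\nu|&\leq c_M(\e+\nu^2),\\
|z'-z|&\leq c_M(\eta+\e)(\e+|\nu|+r^2),\\
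\big|1/\tilde\la'-1/\tilde\la-9\e\Tr(C_{t'}^2-C_t^2)\big|&\leq c_M(\e^2+\e\eta+\nu^2).
\end{align*}
\item[(d)] We have $\eta'\leq\frac12\eta+c_M(\e+|\nu|+|z|)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We work in units of $r'$ and omit the index $1$ from the seminorms. Thus $r=1/M$, $t\in\{0,M^{-2}\}$, the mesh is $a\leq1/M$, and the side is $L\geq10$. Write
\[
F_s=DV_s,\qquad \Phi_s=\Phi_s^{\la,1/M},\qquad R_s=F_s-\Phi_s,\qquad R=R_t=DP .
\]
By the definition of $\eta$,
\begin{equation}\label{old}
[R]_{j,1/M}\leq M^{3-j}\eta,\qquad0\leq j\leq5 .
\end{equation}

\emph{Step 1: a bound for all fields.} Let
\[
\mathcal A_sG=a^{-4}\sum_{y,y'}\dot C_s(y,y')\,\partial_y\partial_{y'}G,\qquad \mathcal L_sG=\frac\e2\mathcal A_sG-DG\,\dot C_sF_s .
\]
By \eqref{kernel}, we have $[\mathcal A_sG]_j\leq c_M[G]_{j+2}$. Polchinski's equation and \eqref{EL} give
\begin{equation}\label{pol}
\partial_sF_s=\mathcal L_sF_s,\qquad\partial_sR_s=\mathcal L_sR_s-D\Phi_s\,\dot C_sR_s+\frac\e2\mathcal A_s\Phi_s .
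\end{equation}
All derivatives of $F_s$ are bounded, because they are sums of cumulants of bounded variables.

Differentiate the second equation at most five times. Each partial derivative of $R_s$ solves a scalar equation with the same operator $\mathcal L_s$. Its source contains no derivative of $R_s$ of order higher than five. We apply the maximum principle to each of these equations and sum with the weights. By Lemma \ref{classical}, this gives
\[
\|R_s\|\leq M^3\eta+c_M\int_t^s\big(\e+\|R_\tau\|+\|R_\tau\|^2\big)\,d\tau .
\]
If $\eta_*$ is small, it follows that $\|R_s\|\leq c_M(\eta+\e)\leq1$.

\emph{Step 2: the coupling constants.} Let $m_s$, $\la_s$, $\kappa_s$ and $z_s$ be defined from $F_s$ as above. The numbers $m_s$, $\la_s-\la$ and $z_s$ are $O(\|R_s\|)$. Put
\[
d_s=L^{-4}\Tr\dot C_s,\qquad d_s'=L^{-4}\Tr(\dot C_sC_s).
\]
Both are at most $c_M$.

At the constant field $\alpha$, the operator $D\Phi_s$ equals $q(1+qC_s)^{-1}$, where $q=3\la u^2=3\la\alpha^2-6s\la^2\alpha^4+O(\alpha^6)$. Since $\Phi_s$ is a gradient,
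\[
\mathcal A_s\Phi_s=L^{-4}\frac d{d\alpha}\Tr(\dot C_sD\Phi_s)=6\la d_s\,\alpha-\la^2(24s\,d_s+36\,d_s')\,\alpha^3+O(\alpha^5).
\]
The operator $\dot C_s$ is the identity on constants. Hence the first equation in \eqref{pol} yields
\begin{align*}
\dot m_s&=-m_s^2+3\e\la d_s+O(\e\|R_s\|),\\
\dot\la_s&=-4m_s\la_s-\e\la^2(12s\,d_s+18\,d_s')+O(\e\|R_s\|).
\end{align*}
As $m_t=M^2\nu$, we get $|m_s|\leq c_M(|\nu|+\e)$. This proves the first estimate in (c), as well as
\begin{equation}\label{dla}
|\la'-\la|\leq c_M(|\nu|+\e).
\end{equation}
Together with Step 1 and Lemma \ref{classical}(i), this proves (a).

In the derivative of $\la_s(1+4sm_s)$, the terms $4m_s\la_s$ and $12\e\la^2s\,d_s$ cancel. We are left with
\[
\frac d{ds}\big[\la_s(1+4sm_s)\big]=-18\,\e\la^2d_s'+O(\e^2+\e\eta+\nu^2).
\]
In the original units, $2\int_t^1d_s'\,ds$ is $\Tr(C_{t'}^2-C_t^2)$. Since $\la=\tilde\la+O(\nu)$, the third estimate in (c) follows.

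Next, $D^3\Phi_s(0)$ is $6\la$ times the pointwise product. Therefore
\[
\partial_s\kappa_s(p)=\theta'(s\omega(p))\,\kappa_s(p)^2+3\e\la d_s+\e\,k_s(p),
\]
where $k_s$ is the symbol of an even kernel with weighted norm $O(\|R_s\|)$. Subtract the equations at $p_1$ and at $0$, and use $\kappa_s(p_1)=m_s+z_s\omega(p_1)$. We obtain
\[
|\dot z_s|\leq c_M\|R_s\|\,\big(|m_s|+\omega(p_1)+\e\big).
\]
Since $\omega(p_1)\leq cL^{-2}$, this gives the second estimate in (c).

In all three estimates we have used that $V'$ and $V_1$ have the same numbers $m$, $\la$ and $z$. This follows from the second part of (b), which we prove next. It also shows that $V'$ is admissible.

\emph{Step 3: the truncation.} Let $\ph\in E_1$ with $|\ph|_\infty\leq A_0$. Then $\Pi\ph=\ph$, and $|u|_\infty\leq A$ by Lemma \ref{classical}(ii). So the two classical potentials in \eqref{new} have the same value and the same gradient at $\ph$. This proves the second part of (b).

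For a general $\ph\in E_1$, let $u$ be the minimizer for $\cT_1^{\la',1/2}$. We have $W_{1/2}-W_1\geq c_A^{-1}(|\cdot|-3A)_+$, and so
\[
\cT_1^{\la',1/M}(\ph)-\cT_1^{\la',1}(\ph)\geq\la'\int(W_{1/2}-W_1)(u)\geq c_A^{-1}\int(|\ph|-3A-c_1)_+ .
\]
On the other hand, (a) gives
\[
|\hat P(\ph)-\hat P(\Pi\ph)|\leq c_M(\eta+\e)\,|\ph-\chi(\ph)|_1\leq c_M(\eta+\e)\int(|\ph|-3A-c_1)_+ .
\]
Hence $V'\leq V_1$ on $E_1$ if $\eta_*$ is small.

\emph{Step 4: comparison with the classical flow.} Let $g_s$ be a centered Gaussian process with independent increments as $s$ decreases from $1$, with covariance $\e(C_1-C_s)$. Define
\begin{equation}\label{X}
X_s=\ph+g_s-\int_s^1\dot C_\tau F_\tau(X_\tau)\,d\tau,\qquad
\Omega_s=1-\int_s^1\Omega_\tau\,D\Phi_\tau(X_\tau)\,\dot C_\tau\,d\tau .
\end{equation}
As $s$ decreases, $X_s$ has generator $\mathcal L_s$. By It\^o's formula and \eqref{pol}, the process $F_s(X_s)$ is a martingale, and
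\begin{equation}\label{duhamel}
R_1(\ph)=\bE\,\Omega_tR(X_t)+\frac\e2\int_t^1\bE\,\Omega_s\,\mathcal A_s\Phi_s(X_s)\,ds .
\end{equation}
If we replace $g$ by $0$ and $F$ by $\Phi$, then $X_s$ becomes
\[
Y_s=\ph-(C_1-C_s)\Phi_1(\ph)=u+C_s\Phi_1(\ph),
\]
and $\Omega_s$ becomes the transpose $DY_s^*$.

For random maps, let $[\,\cdot\,]_j$ include a supremum over the noise, and let $[\,\cdot\,]_j^{\bE}$ be defined with $\bE|\cdot|$ in place of $|\cdot|$. By \eqref{chain} and Gronwall's lemma, $[X_s]_j\leq c_M$ for $1\leq j\leq5$, and $[\Omega_s]_j\leq c_M$ for $0\leq j\leq5$. Hence the last term in \eqref{duhamel} has norm at most $c_M\e$.

We estimate differences through the identity $G(X)-G(Y)=\int_0^1DG(Y+\tau(X-Y))(X-Y)\,d\tau$. After differentiation, each term has one factor that is estimated in mean, while the other factors are estimated pathwise. Taking $G=\Phi_s$ and $G=D\Phi_s$, and using $\bE|g_s(x)|\leq c_M\sqrt\e$, we get from Gronwall's lemma
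\[
[X_s-Y_s]^{\bE}_j+[\Omega_s-DY_s^*]^{\bE}_j\leq c_M(\sqrt\e+\eta),\qquad j\leq5 .
\]
The same identity with $G=R$ gives $[R(X_t)-R(Y_t)]_j^{\bE}\leq c_M\eta(\sqrt\e+\eta)$ for $j\leq4$. For $j=5$ it gives this bound for every term except
\[
\big(D^5R(X_t)-D^5R(Y_t)\big)(DY_t,\dots,DY_t),
\]
which would require a sixth derivative of $R$. In this term we simply bound the bracket by $2[R]_5\leq2M^{-2}\eta$.

Let $Z=Y_t\circ\Pi$. By Lemma \ref{classical}(ii), the minimizer at $\Pi\ph$ is bounded by $c_A$. So $\Phi_1\circ\Pi$ does not depend on $M$ once $M\geq M_0(A)$, and $[Z]_j\leq c_A$ for $j\leq6$. The exceptional term above therefore contributes at most $c_AM^{-2}\eta$ after composition with $\Pi$. Using also \eqref{dla}, we arrive at
\begin{equation}\label{almost}
\eta'\leq c_A\|R\circ Z\|+c_AM^{-2}\eta+c_M\big(\e+|\nu|+\eta\sqrt\e+\eta^2\big).
\end{equation}

\emph{Step 5: contraction.} The map $Y_t$ commutes with translations. Hence $\nabla_iZ$ is an average of $DY_t$, taken on the segment between $\Pi\ph$ and its translate by one lattice step, applied to $\nabla_i\Pi\ph$. On such segments the minimizer is again bounded by $c_A$. Iterating, and using \eqref{kernel} for $S_1$, we find that all discrete derivatives of $Z$ of order at most three have norm at most $c_A$.

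Since $R$ is odd, we may write
\[
R(\psi)=k*\psi+\tfrac16D^3R(0)(\psi,\psi,\psi)+R_4(\psi),
\]
where $k$ is the kernel with symbol $\kappa$. We treat the three terms in reverse order.

By Taylor's formula, on $\{|\psi|_\infty\leq c_A\}$ all derivatives of $R_4$ up to order five are controlled by $[R]_4+[R]_5$. By \eqref{old}, this gives $\|R_4\circ Z\|\leq c_A\eta/M$.

The kernel of $D^3R(0)$ has sum zero. So we may replace $\prod_i\psi(x+y_i)$ by $\prod_i\psi(x+y_i)-\psi(x)^3$. Where $\max|y_i|\leq1$, this difference is a sum of terms that contain $\nabla\psi$, with total coefficient at most $c\max|y_i|$. Where $\max|y_i|>1$, the weight at scale $1$ is at most $8M^{-3}$ times the weight at scale $1/M$. In both cases \eqref{old} gives the bound $c_A\eta/M$.

The kernel $k$ is invariant under reflections and permutations of the coordinates. By the discrete Taylor formula,
\[
k*\psi=M^2\nu\,\psi-\tilde z\,\Delta\psi+\text{remainder},\qquad\tilde z=-\frac18\sum_{|y|\leq1}k(y)|y|^2 .
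\]
The remainder consists of third differences of $\psi$, with total coefficient at most $c\sum|k(y)||y|^3$, and of the terms with $|y|>1$. By \eqref{old}, both parts contribute at most $c_A\eta/M$ when $\psi=Z$. Expanding $\cos(p_1\cdot y)-1$ in the same way gives $|z-\tilde z|\leq c\eta/M$.

Altogether,
\[
\|R\circ Z\|\leq c_A\big(\eta/M+M^2|\nu|+|z|\big).
\]
We insert this in \eqref{almost}, choose $M$ large, and then choose $\eta_*$ small. This proves (d).
\end{proof}

\subsection{The choice of the mass}

Let $r_k=M^k\delta$, $t_0=0$, and $t_k=r_k^2$ for $k\geq1$. Let $n$ be the largest integer such that $r_n\leq\max(\e^{1/8},\delta^{1/2})$, and put $\ell=r_n$ and $e_k=\e+\ell r_k$. By Hypothesis \ref{H1},
\begin{equation}\label{ell}
\ell\to0,\qquad\frac\ell\delta\to\infty,\qquad\e\,\ell^{-4}\to0,\qquad\e\log\frac\ell\delta\to\rho,\qquad n\leq\frac c\e,\qquad\sum_{k\leq n}e_k\leq c .
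\end{equation}

We start from
\[
V^{(0)}(\ph)=\int\Big(W_\delta(\ph)+\frac\mu2\chi_\delta(\ph)^2\Big),
\]
and we define $V^{(k+1)}=(V^{(k)})'$. The potential $V^{(0)}$ is admissible, with $\tilde\la_0=1$, $z_0=0$, $\nu_0=\delta^2\mu$ and $\eta_0\leq c_A|\nu_0|$.

We have $u^4/4-W_1(u)\geq u^2/c_A$ for $|u|\geq3A$. Hence, if $\nu_0$ is small,
\begin{equation}\label{init}
V^{(0)}(\ph)\leq\int\Big(\frac{\ph^4}4+\frac\mu2\ph^2\Big),\qquad\text{with equality if }\delta|\ph|_\infty\leq A .
\end{equation}

\begin{Proposition}\label{flow}
Let $m_*=\la_\rho b^2+1$. For small $\e$ there is a compact interval $I_\e$ such that, for $\mu\in I_\e$, Proposition \ref{step} applies for all $k<n$. Uniformly in $\mu\in I_\e$,
\[
\eta_k\leq c_Me_k\quad(k\leq n),\qquad\la_n\to\la_\rho,\qquad|m_n|\leq m_*+o(1).
\]
At the two endpoints of $I_\e$, the number $m_n$ tends to $m_*$ and to $-m_*$.
\end{Proposition}

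\begin{proof}
Put $\bar\nu_k=B\e+m_*\ell r_k$, where $B$ is the constant in the first estimate of Proposition \ref{step}(c).

Suppose that $|\nu_j|\leq\bar\nu_j$ for all $j\leq k$. As long as Proposition \ref{step} applies, it gives
\[
\eta_{j+1}\leq\tfrac12\eta_j+c_M(e_j+|z_j|),\qquad|z_j|\leq c_M\sum_{i<j}e_i(\eta_i+\e).
\]
The sequence $e_j$ is increasing and has bounded sum. So the discrete Gronwall lemma gives $\eta_j\leq c_Me_j$.

Summing the third estimate in (c), we obtain
\[
1/\tilde\la_j=1+9\e\Tr C_{t_j}^2+O(e_n).
\]
The symbol of $C_t$ is $1/\omega$ when $t\omega\geq1$, and it is at most $ct$ otherwise. Comparing the sum over frequencies with $(2\pi)^{-4}\int|p|^{-4}dp$, we get
\[
\Tr C_{t_j}^2=\frac1{8\pi^2}\log\frac{r_j}\delta+O(1).
\]
For small $\e$, it follows by induction that the assumptions of Proposition \ref{step} hold for all $j\leq k$. If $k=n$, it also follows from \eqref{ell} that $\la_n\to\la_\rho$.

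It remains to choose $\mu$. Suppose that $|\nu_j|\leq\bar\nu_j$ for $j\leq k$ on some interval of masses, and that $\nu_k$ takes the values $\pm\bar\nu_k$ at its endpoints. Such an interval exists for $k=0$. At the endpoints, $\nu_{k+1}$ has the same sign as $\nu_k$, and
\[
|\nu_{k+1}|\geq(M^2-2)\bar\nu_k\geq\bar\nu_{k+1}.
\]
Since $\nu_{k+1}$ is continuous in $\mu$, there is a subinterval with the same property for $k+1$. We let $I_\e$ be the last of these intervals, and we note that $\bar\nu_n/\ell^2\to m_*$.
\end{proof}

\section{Proof of Conditions 1 and 2}\label{verif}

Until Section \ref{last}, we let $\mu$ be any point of $I_\e$. Passing to a subsequence, we assume that $m_n\to m$. Let
\[
U_m(x)=\int\Big(\frac12|\nabla x|^2+\frac{\la_\rho}4x^4+\frac m2x^2\Big).
\]

\subsection{A representation of the invariant measure}

For $\ph\in E_\ell$, we define
\[
\cQ(\ph)=\tfrac12\lb\ph,-\Delta\,\theta(-\ell^2\Delta)^{-1}\ph\rb,\qquad\cE=\cQ+\cT^{\la_n,\ell}_{\ell^2},\qquad\cS=\cQ+V^{(n)}-V^{(n)}(0).
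\]
Let $\ph_n$ be a random element of $E_\ell$ with density proportional to $e^{-\cS/\e}$. Since $\ell/\delta\to\infty$, the lattice integrals of the polynomial expressions below agree with their integrals over $\T^4$.

\begin{Lemma}\label{top}
\begin{enumerate}
\item[(i)] We have $|\ph|_{H^1}\leq c(1+\cE(\ph))$. For each $E$ and for small $\e$, we have $\bP(\cE(\ph_n)>E)\leq e^{-(E/4-c)/\e}$. Here $c$ does not depend on $A$ or $M$.
\item[(ii)] The variables $\ph_n$ satisfy a large deviation principle in $H^{-\sigma}$, with action $U_m-\min U_m$.
\item[(iii)] For each trigonometric polynomial $J$, we have $\lb D\cS,J\rb=\lb DU_m,J\rb+o(1)$ uniformly on $\{\cE\leq E\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $\cT=\cT^{\la_n,\ell}_{\ell^2}$, let $u$ be the minimizer, and let $\psi=\chi_\ell(\ph)$. We have
\begin{equation}\label{Tlow}
\cT(\ph)\geq\la_n\int W_\ell(u)+c^{-1}\ell^{-2}|u-\ph|_2^2,\qquad W_\ell(u)\geq|u|-1 .
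\end{equation}
Hence $|\bar\ph|\leq c(1+\cT(\ph))$. Since $|\nabla\ph|_2^2\leq2\cQ(\ph)$, the first claim in (i) follows.

The function $\hat P$ from the last step satisfies $\|D\hat P\|_\ell\leq c_M\ell^2$. So the symbol of $S_\ell D^2\hat P(0)S_\ell$ is $m_n+O(\ell^2\omega)$, and Taylor's formula gives
\[
\cS(\ph)=\cE(\ph)+\frac{m_n}2|\psi|_2^2+O(\ell^2)\big(|\nabla\psi|_2^2+|\psi|_4^4\big).
\]
We compare $\psi$ with $\chi_\ell(u)$ by means of \eqref{Tlow}, and we distinguish the regions $\ell|u|\leq A$ and $\ell|u|>A$. This gives
\[
|\psi|_4^4\leq c_A\,\cE,\qquad|\psi|_2^2\leq c\,\cE^{1/2}+c_A\ell^2\cE .
\]
Therefore, for small $\e$,
\begin{equation}\label{Slow}
\cS\geq\tfrac12\cE-c\quad\text{on }E_\ell,\qquad\cS=\cE+\frac m2|\ph|_2^2+o(1)\quad\text{on }\{\cE\leq E\}.
\end{equation}

Since $[DV^{(n)}]_{4,\ell}\leq c_M\ell$ and $\eta_n\to0$, Taylor's formula also gives
\[
\lb DV^{(n)}(\ph),J\rb=\lb\la_n\ph^3+m_n\ph,J\rb+o(1)\,(1+|\ph|_4^4),
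\]
which proves (iii). In the same way, for a fixed trigonometric polynomial $x$, we have $D\cT(x)\to\la_\rho x^3$ uniformly and $\cT(x)\to\frac{\la_\rho}4\int x^4$.

The convex function $\cT$ lies above its tangent plane at each such $x$. It follows that $\liminf\cS(\ph_\e)\geq U_m(\ph)$ whenever $\cE(\ph_\e)$ is bounded and $\ph_\e\to\ph$ weakly in $H^1$. In the other direction, $\cT(\ph)\leq\frac{\la_n}4\int\ph^4$.

Let $Z_0$ be the integral of $e^{-\cQ/\e}$ over the mean-zero part of $E_\ell$. By \eqref{ell}, the dimension of $E_\ell$ is $o(1/\e)$. Hence, for every $\alpha\in(0,1]$,
\[
\int e^{-\alpha\cE/\e}\,d\ph\leq Z_0\,e^{o(1/\e)} .
\]
For the same reason, the set $\{x+\ph:\cQ(\ph)\leq\varrho^2,\ |\bar\ph|\leq\varrho\}$ has Lebesgue measure at least $\varrho Z_0$ for small $\e$. On this set, $\cS\leq U_m(x)+c_x\varrho+o(1)$.

These two facts, with $\alpha=1/4$ and $x=0$, together with \eqref{Slow}, prove the tail bound in (i). Letting $\alpha\to0$ in the first fact, and using the lower limit above, gives the upper bound in (ii). The second fact gives the lower bound, since trigonometric polynomials are dense in $H^1$.
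\end{proof}

Given $\ph_n$, we run the diffusion \eqref{X} on each interval $[t_k,t_{k+1}]$, from $k=n-1$ down to $k=0$. On the $k$-th interval we use the potential $V^{(k)}$ and an independent noise $g^{(k)}$. This defines a continuous process $X_s$, for $s\in[0,\ell^2]$. We put $\ph_k=X_{t_k}$, so that $\ph_k\in E_{r_k}$ for $k\geq1$.

The diffusion \eqref{X} is a Doob transform of $g$. Hence, given $\ph_{k+1}$, the law of $\ph_k$ has density
\begin{equation}\label{doob}
\exp\Big(\frac1\e\big[V^{(k)}_{t_{k+1}}(\ph_{k+1})-V^{(k)}(\ph_k)\big]\Big)
\end{equation}
with respect to the Gaussian law of mean $\ph_{k+1}$ and covariance $\e(C_{t_{k+1}}-C_{t_k})$. We consider the events
\[
G=\Big\{\cE(\ph_n)\leq E_0,\ \max_kr_k|\ph_k|_\infty\leq\frac{A_0}2\Big\},\qquad G'=\Big\{\max_kr_k|\ph_k|_\infty<A_0\Big\}.
\]

\begin{Lemma}\label{rep}
Given $K\geq1$, we can choose $E_0$, then $A$, and then any sufficiently large $M$, so that for small $\e$ we have $\bP(G^c)\leq e^{-K/\e}$ and
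\[
\pi_\e=\mathsf c\,\bP(\ph_0\in\cdot\,,\,G')+\pi' .
\]
Here $1\leq\mathsf c\leq1/\bP(G')$, and $\pi'$ is a nonnegative measure of mass at most $e^{-K/\e}$.
\end{Lemma}

\begin{proof}
By Lemma \ref{top}(i), we can choose $E_0$, independently of $A$, so that $\bP(\cE(\ph_n)>E_0)\leq e^{-(K+1)/\e}$. By Bernstein's inequality, $\ell|\ph_n|_\infty\leq c|\ph_n|_4$. This is at most $A_0/2$ on $\{\cE\leq E_0\}$ if $A$ is large.

Now work in units of $r_{k+1}$, and assume $|\ph_{k+1}|_\infty\leq A_0/2$. Since $F_s(X_s)$ is a martingale, the conditional mean of $\ph_k$ is $\ph_{k+1}-(C_1-C_{t_k})F_1(\ph_{k+1})$. By Lemma \ref{classical}(ii) and Proposition \ref{step}(a), it is bounded by $c_A$, and hence by $MA_0/4$ for large $M$.

Moreover, $D^2V^{(k)}\geq-M^2\eta_k=o(1)$. So the law \eqref{doob} has a log-concave density with respect to the Gaussian law with twice the covariance. By the Brascamp--Lieb inequality \cite{BL} and \eqref{kernel}, each $\ph_k(x)$ is sub-Gaussian around its mean, with variance parameter $c\,\e M^2$. Thus the conditional probability that $|\ph_k|_\infty>MA_0/2$ is at most $2N^4e^{-A_0^2/(c\e)}$.

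We have $nN^4\leq e^{(4\rho+1)/\e}$. So the bound on $\bP(G^c)$ holds for large $A$.

For the second claim, consider the reference measure under which $\ph_n$ has density $e^{-\cQ/\e}$ and the increments $\ph_k-\ph_{k+1}$ are independent and Gaussian. Under it, $\ph_0$ has density proportional to $e^{-|\nabla\ph|_2^2/2\e}$. By \eqref{doob}, the law of $(\ph_k)_{k\leq n}$ under $\bP$ has density proportional to
\[
\exp\Big(-\frac1\e\Big[V^{(0)}(\ph_0)+\sum_{k<n}\big(V^{(k+1)}-V^{(k)}_{t_{k+1}}\big)(\ph_{k+1})\Big]\Big)
\]
with respect to this reference measure. By Proposition \ref{step}(b) and \eqref{init}, the bracket is at most $\int(\frac14\ph_0^4+\frac\mu2\ph_0^2)$, with equality on $G'$. Hence, for some constant $\mathsf c$,
\[
\mathsf c\,\bP(\ph_0\in\cdot\,,\,G')\leq\pi_\e\leq\mathsf c\,\bP(\ph_0\in\cdot\,).
\]
Comparing the total masses completes the proof.
\end{proof}

\subsection{The tangent process}

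Fix a trigonometric polynomial $J$. It belongs to $E_\ell$ for small $\e$. Let $h_s$ be the derivative of $X_s$ with respect to $\ph_n$ in the direction $J$, the noises being fixed. Then
\[
h_s=J-\int_s^{\ell^2}\dot C_\tau\,DF_\tau(X_\tau)h_\tau\,d\tau,
\]
and we put $h^*=\sup_s|h_s|_\infty$. In this subsection the constants may depend on $J$.

\begin{Lemma}\label{tangent}
If $M$ is large enough, there is $q\geq1/(c_M\e)$ such that $\bE[(h^*)^q;G']\leq e^{c_M/\e}$. Moreover, for every $\alpha>0$,
\[
\lim_{\e\to0}\e\log\bP\big(G,\ |h_0-J|_2+|\lb\ph_0-\ph_n,J\rb|>\alpha\big)=-\infty .
\]
\end{Lemma}

\begin{proof}
\emph{Step 1: the size of the field, summed over the scales.} Put
\[
\xi_k=r_k|\ph_k|,\qquad\gamma_k=r_{k+1}\sup_s|g^{(k)}_s|,\qquad\beta_k=\xi_{k+1}^2+\gamma_k^2 .
\]
These are random functions on $\Lambda$. We work in units of $r_{k+1}$, with the notation of the proof of Proposition \ref{step}.

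Since $F_s(0)=R_s(0)=0$, Gronwall's lemma gives
\begin{equation}\label{Xsize}
|X_s|^2\leq c_M\,\av\beta_k,\qquad|X_s-Y_s|\leq c_M\,\av\gamma_k+c_Me_k\,\av\xi_{k+1}.
\end{equation}
Recall that $Y_{t_k}=u+\la_kC_{t_k}W_{1/M}'(u)$. We have $[C_{t_k}]_1\leq cM^{-2}$ and $|W'_{1/M}(u)|\leq c_AM^2|u|$. So Lemma \ref{classical}(ii) gives $|Y_{t_k}|\leq c_A\av\xi_{k+1}$.

Now $\xi_k=|X_{t_k}|/M$. For large $M$ and small $\e$, we deduce that
\[
\xi_k^2\leq\tfrac12\,\av\xi_{k+1}^2+c_M\,\av\gamma_k^2 .
\]
Let $p_k$ be arbitrary deterministic probability measures on $\Lambda$. Iterating the last inequality, we obtain on $G'$
\[
\sum_kp_k(\beta_k)\leq2A_0^2+c_M\sum_kp_k'(\gamma_k^2),
\]
for some other deterministic probability measures $p_k'$. The $\gamma_k$ are independent, and $\bE\exp(\gamma_k(x)^2/c_M\e)\leq2$ by the reflection principle. Since $n\leq c/\e$, Jensen's inequality gives
\begin{equation}\label{beta}
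\bE\Big[\exp\Big(\frac1{c_M\e}\sum_kp_k(\beta_k)\Big);G'\Big]\leq e^{c_M/\e}.
\end{equation}

\emph{Step 2: moments of $h^*$.} For $s\in[t_k,t_{k+1}]$, Gronwall's lemma gives $|h_s|\leq c_M\av|h_{t_{k+1}}|$. We expand $DF_s$ around the zero field. The term $DF_s(0)$ has norm at most $c_Me_k$, and $D^2F_s(0)=0$. Together with \eqref{Xsize}, this gives
\[
\sup_s|h_s(x)|\leq|h_{t_{k+1}}(x)|+c_M\,\mathsf E\big[(e_k+\beta_k(x+y))\,|h_{t_{k+1}}(x+y')|\big],
\]
where $\mathsf E$ is the average over a deterministic law for $(y,y')$.

We now use Jensen's inequality and the bound $(a_1+\kappa a_2)^q\leq e^{q\kappa}(a_1^q+a_2^q)$. For another deterministic law,
\[
\sup_s|h_s(x)|^q\leq2\,\mathsf E\big[e^{c_Mq(e_k+\beta_k(x+y))}\,|h_{t_{k+1}}(x+y')|^q\big].
\]
Iterating, we bound $|h_s(x)|^q$ by $2^n|J|_\infty^q$ times a deterministic average of quantities of the form $\exp(c_Mq\sum_k(e_k+\beta_k(y_k)))$.

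Take $q$ to be a small multiple of $1/\e$, apply \eqref{beta}, and sum over $x$ and $k$. This proves the first claim.

Consequently, for every $K'$ there is $B'$ such that, on $G'$ and outside an event of probability $e^{-K'/\e}$,
\begin{equation}\label{Bprime}
h^*\leq B',\qquad\sum_k\int\beta_k\leq B' .
\end{equation}
It is therefore enough to prove the second claim on the event where $G$ and \eqref{Bprime} hold, for each fixed $B'$. From now on we use the original units, and the constants may depend on $A$, $M$ and $B'$.

\emph{Step 3: the convergence of $h_0$.} Inside each interval, $DF_s(X_s)h_s$ is a martingale as $s$ decreases. Its differential is $D^2F_s(X_s)(h_s,dg_s)$.

On $G'$, Proposition \ref{step}(b) shows that this process jumps at $t_k$ by
\[
j_k=(1-S_{r_k})\,D^2\hat P(\ph_k)\,h_{t_k},
\]
where $\hat P$ comes from the step that ends at $t_k$. Here we have used that $h_{t_k}\in E_{r_k}$. By Fubini's theorem,
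\[
J-h_0=C_{\ell^2}D^2V^{(n)}(\ph_n)J+\sum_{k=1}^nC_{t_k}j_k+\cM_0,\qquad\cM_s=\int_s^{\ell^2}C_\tau D^2F_\tau(X_\tau)(h_\tau,dg_\tau).
\]

The first term has $L^2$ norm at most $c(\eta_n+\ell^2|\ph_n|_4^2)$, which tends to zero.

For the second term, note that the symbol of $t_k^{-1}C_{t_k}(1-S_{r_k})$ is at most $(t_k\omega)^{-1}\mathbf 1_{t_k\omega\geq1}$. The squares of these symbols have a bounded sum over $k$. By the Cauchy--Schwarz inequality in Fourier space, the second term has squared norm at most $c\sum_ke_k^2$, which tends to zero.

For the third term, let $T_s=C_sD^2F_s(X_s)(h_s,\cdot)$, where $s\in[t_k,t_{k+1}]$. By \eqref{Xsize} and $D^2F_s(0)=0$,
\[
\Big(\sum_y|T_s(x,y)|\Big)^2\leq c\,r_{k+1}^2\,(\av\beta_k)(x),\qquad\|T_s\|_{L^2\to L^2}\leq c\,r_{k+1}.
\]
The first bound and \eqref{kernel} show that the trace of the quadratic variation of $\cM$ satisfies
\[
\e\int_0^{\ell^2}\Tr(T_s\dot C_sT_s^*)\,ds\leq c\,\e\sum_k\int\beta_k\leq c\,\e .
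\]
Stop $\cM$ when its $L^2$ norm reaches $\ell$. By the second bound, the real martingale $\int\lb\cM,d\cM\rb$ has quadratic variation at most $c\,\e\ell^6$ up to that time. If the level $\ell$ is reached, It\^o's formula shows that this martingale exceeds $(\ell^2-c\e)/2\geq\ell^2/4$. By the exponential martingale inequality, this has probability at most $\exp(-1/(c\,\e\ell^2))$, which is superexponentially small.

\emph{Step 4: the convergence of $\ph_0-\ph_n$.} We apply the same decomposition to the martingale $F_s(X_s)$. Its jumps are orthogonal to $C_sJ$, because $S_{r_k}J=J$. Hence, on $G'$, the quantity
\[
\lb\ph_0-\ph_n,J\rb+\lb DV^{(n)}(\ph_n),C_{\ell^2}J\rb
\]
is the terminal value of a continuous martingale. Since $C_s\leq cs$ and $\|DF_s\|_{L^2\to L^2}\leq c\,r_{k+1}^{-2}$, this martingale has quadratic variation at most $c\,\e\ell^2$. On $G$, the second summand is $O(\ell^2)$. The exponential martingale inequality concludes the proof.
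\end{proof}

\subsection{Conclusion}\label{last}

\emph{Proof of Condition 1.} Fix $K\geq1$. We combine Lemma \ref{top}(ii) with Lemmas \ref{rep} and \ref{tangent}. They show that, under $\pi_\e$, every finite family of Fourier coefficients satisfies the large deviation bounds induced by $U_m-\min U_m$, up to an additive error $c\,e^{-K/\e}$ in the probabilities.

In particular, $\bar u^2$ converges in probability to $\max(-m,0)/\la_\rho$. By \eqref{UI}, so does its mean. At the two endpoints of $I_\e$, the limits are $0$ and $m_*/\la_\rho>b^2$.

Since $\int\bar u^2d\pi_\e$ is monotone in $\mu$, the mass in Hypothesis \ref{H2} belongs to $I_\e$ for small $\e$. For this mass, every limit point of $m_n$ must equal $-\la_\rho b^2$. Hence $U_m-\min U_m=U$.

As $K$ is arbitrary, the Dawson--G\"artner theorem gives the large deviation principle with action $U$ in the product topology of the Fourier coefficients. By \eqref{GD} and Jensen's inequality,
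\[
\int\exp\big(|u-\bar u|^2_{H^{-\sigma'}}/c\e\big)\,d\pi_\e\leq2\qquad\text{for each }\sigma'>1 .
\]
So the family $\pi_\e$ is exponentially tight in $H^{-\sigma}$. By the inverse contraction principle \cite[Section 4.2]{DZ}, the large deviation principle holds in $H^{-\sigma}$. \qed

\medskip
\noindent\emph{Proof of Condition 2.} Take $K=2K_0+2$. Let $\bP^*$ be the sum of $\mathsf c\,\bP|_{G'}$ and of $\pi'$, the latter placed on a disjoint copy of $\R^\Lambda$. Under $\bP^*$, the variable $\ph_0$ has law $\pi_\e$. Set
\[
\Theta=\zeta\big(2\max_kr_k|\ph_k|_\infty/A_0\big),
\]
with $\Theta=0$ on the extra copy. Then $\Theta=1$ on $G$ and $\Theta=0$ off $G'$. For fixed noises, $\Theta$ is a compactly supported Lipschitz function of $\ph_n$, and $|\partial_J\Theta|\leq c\,h^*\mathbf 1_{G'}$.

We integrate by parts in the direction $J$, once in the variable $\ph_0$ and once in the variable $\ph_n$. For $f\in C_c^\infty(\R^\Lambda)$, this gives
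\begin{align*}
\e\,\bE^*\lb D(f^2)(\ph_0),J\rb&=\bE^*\big[f^2(\ph_0)\,\lb D\cH(\ph_0),J\rb\big],\\
\e\,\bE^*\lb D(f^2)(\ph_0),\Theta h_0\rb&=\bE^*\big[f^2(\ph_0)\,\big(\Theta\,\lb D\cS(\ph_n),J\rb-\e\,\partial_J\Theta\big)\big].
\end{align*}
Subtract these identities, multiply by $\alpha$, and use $2ab\leq a^2+b^2$. We obtain \eqref{repl} with
\[
\Psi_\e=\bE^*\big[\Theta\,\lb D\cS(\ph_n),J\rb-\e\,\partial_J\Theta\,\big|\,\ph_0\big],\qquad\Upsilon_\e=\bE^*\big[\,|J-\Theta h_0|_2^2\,\big|\,\ph_0\big].
\]

Let $\varpi_\e$ be $K_0$-regular, and let $\mathbf Q=\frac{d\varpi_\e}{d\pi_\e}(\ph_0)\,\bP^*$. For every event $\mathcal B$ we have $\mathbf Q(\mathcal B)\leq e^{K_0/\e}\,\bP^*(\mathcal B)^{1/2}$. In particular,
\[
\mathbf Q(G^c)\leq2e^{-1/\e},
\]
and the exceptional events in Lemma \ref{tangent} are negligible under $\mathbf Q$. By the first claim of that lemma and H\"older's inequality, the fourth moment of $h^*\mathbf 1_{G'}$ under $\mathbf Q$ is bounded.

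It follows that $\int\Upsilon_\e\,d\varpi_\e\to0$, and that the term $\e\,\partial_J\Theta$ is negligible. On $G'$ we have $|\lb D\cS(\ph_n),J\rb|\leq c_M\ell^{-3}$, so the contribution of $G^c$ is also negligible. By Lemma \ref{top}(iii),
\[
\int\Psi_\e\,d\varpi_\e=\bE_{\mathbf Q}\big[\lb DU(\ph_n),J\rb;G\big]+o(1).
\]
The right-hand side is bounded, because $|\ph_n|_{H^1}\leq E_1:=c(1+E_0)$ on $G$.

Finally, suppose that $\varpi_\e$ converges to the Dirac mass at $x$. By Lemma \ref{tangent}, each Fourier coefficient of $\ph_n$ converges to that of $x$ in $\mathbf Q$-probability. Therefore $|x|_{H^1}\leq E_1$. Since $H^1$ embeds compactly in $L^3$, we also have $\ph_n\to x$ in $L^3$, in probability. Hence $\int\Psi_\e\,d\varpi_\e\to\lb DU(x),J\rb$. \qed

\appendix
\section{Appendix}

We first prove a resolvent bound that is uniform over all nonnegative potentials.

\begin{Lemma}\label{res}
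Let $0<t\leq1$ and $r=\max(\sqrt t,\delta)$. There is a function $k\geq0$ on $\Lambda$, with $\sum_yk(y)(1+|y|/r)^3\leq c$, such that for every function $q\geq0$ the matrix $G_q=(C_t^{-1}+q)^{-1}$ satisfies
\[
|G_q(x,y)|\leq t\,k(y-x).
\]
\end{Lemma}

\begin{proof}
We work in units of $r$. Then $a\leq1$, $t\leq1$, and at least one of these two numbers equals $1$. We have
\[
tC_t^{-1}=-t\Delta+\theta_1(-t\Delta)\geq c^{-1},\qquad\theta_1(s)=\frac{s\,\theta(s)}{1-\theta(s)},
\]
and $\theta_1\in C_c^\infty([0,\infty))$. Let $\mathsf G=G_q/t$, which is the inverse of $tC_t^{-1}+tq$.

We start with a Combes--Thomas estimate. Let $w(x)=(1+\kappa|x-x_0|)^8$, with $\kappa\leq1$. Then
\[
0\leq\frac{w(x)}{w(y)}+\frac{w(y)}{w(x)}-2\leq c\,\kappa^2|x-y|^2(1+|x-y|)^{14}.
\]
By \eqref{kernel}, conjugation by $w$ changes the quadratic form of $tC_t^{-1}+tq$ by at most $c\kappa^2$. So, for a small fixed $\kappa$, the operator $w\,\mathsf G\,w^{-1}$ is bounded on $L^2$, uniformly in $q$ and $x_0$.

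Next, let $H_q=(1-t\Delta+tq)^{-1}$ and $B=1-\theta_1(-t\Delta)$. By the maximum principle, $0\leq H_q\leq H_0$ entrywise. The resolvent identity gives
\[
\mathsf G=\sum_{i=0}^3H_q(BH_q)^i+(H_qB)^2\,\mathsf G\,(BH_q)^2 .
\]
The kernels of $H_0$ and $B$ are summable against any polynomial weight, uniformly in $a$ and $t$. This takes care of the sum.

In four dimensions, $a^{-4}H_0^2$ has only a logarithmic singularity and decays exponentially. Hence $(H_qB)^2$ and $(BH_q)^2$ are dominated by a convolution kernel $k_2$ with
\[
\sum_yk_2(y)^2(1+|y|)^{16}\leq c\,a^4 .
\]
By the weighted $L^2$ bound with $x_0=y$, the last term is at most $c\,a^4(1+|x-y|)^{-8}$. This is summable against the weight $(1+|x-y|)^3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{classical}]
The case $t=0$ is immediate. For $t>0$, let $q=\la W''_{1/M}(u)\geq0$. Differentiating \eqref{EL}, we get
\[
Du=1-G_q\,q,\qquad DG_q=-G_q\,(Dq)\,G_q,\qquad\partial_\la\Phi_t=(1-q\,G_q)\,W'_{1/M}(u).
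\]
All derivatives of $W_{1/M}$ of positive order are bounded. So (i) follows from Lemma \ref{res} and \eqref{chain}, by induction on $j$.

For (ii), let $\tilde q=\la W'_{1/M}(u)/u\geq0$, with $\tilde q=0$ where $u=0$. Then \eqref{EL} can be written as
\[
u=G_{\tilde q}\,C_1^{-1}S_1\psi .
\]
The operator $C_1^{-1}S_1$ satisfies \eqref{kernel}, and Lemma \ref{res} applies to $G_{\tilde q}$ uniformly in $\tilde q$. This proves (ii).
\end{proof}

\end{document}
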